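\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gl}{\gamma_{\mathrm{loc}}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Fast dynamo action in mean square by random flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
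We consider the induction equation and the passive scalar equation on the torus, for smooth incompressible velocity fields whose phases perform a Brownian motion. Under a bracket condition, we prove that the exponential growth rate of the mean energy converges as the diffusivity vanishes, and we identify the limit. For magnetic fields in three dimensions, the limit is always positive. Hence all these flows, among them the randomly shifted ABC flow, are fast dynamos in mean square. For scalars, we obtain the alternative between local and global control of the decay rate that was predicted by Haynes and Vanneste. The proof uses H\"ormander commutators to count the eigenvalues of the two-point equation, and compares this count with a trace formula.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The magnetic fields of planets, stars and galaxies are sustained by the motion of a conducting fluid. The fluid stretches the field lines and thereby amplifies the field. It also folds them, so that fields of opposite orientation come close and are cancelled by resistivity. A flow is a \emph{fast dynamo} if amplification prevails, at a rate that does not degenerate when the resistivity tends to zero. It has long been expected that chaotic three-dimensional flows typically have this property \cite{AK,CG}.

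As long as the field is weak, it does not act on the fluid, and it solves the \emph{induction equation}
\begin{equation}\label{ind}
\partial_tB+u\cdot\nabla B-B\cdot\nabla u=\kappa\Delta B,\qquad \nabla\cdot B=0,
\end{equation}
on $\T^3$, where $\T=\R/2\pi\Z$. Omitting the stretching term leads to the \emph{passive scalar equation}
\begin{equation}\label{sca}
\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta,
\end{equation}
which we consider on $\T^d$ for any $d\ge2$. Our velocity fields have the form
\[
u(t,x)=U(x,Y_t),
\]
where $U\in C^\infty(\T^d\times\T^m;\R^d)$ is divergence free in $x$, and $Y_t$ is a Brownian motion on $\T^m$ with generator $\nu\Delta_y$. The constant $\nu>0$ is fixed and arbitrary. These fields are smooth in space, continuous in time, and have a finite correlation time. The main example is the randomly shifted ABC flow $U(x,y)=v(x-y)$, where
\begin{equation}\label{abc}
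v(x)=\alpha_1(0,\sin x_1,\cos x_1)+\alpha_2(\cos x_2,0,\sin x_2)+\alpha_3(\sin x_3,\cos x_3,0),\qquad \alpha_1\alpha_2\alpha_3\neq0.
\end{equation}
Its planar counterpart, $v(x)=(\sin x_2,\sin x_1)$, is the random cellular flow of Navarro-Fern\'andez and Seis \cite{NFS}.

Let $\mathfrak g_y$ be the Lie algebra generated by the vector fields $\partial_y^\alpha U(\cdot,y)$ with $|\alpha|\ge1$. We assume throughout that $\int U(x,y)\dd y=0$ and that, for all $y$ and all $x\ne x'$,
\begin{align}
\{(V(x),DV(x)):V\in\mathfrak g_y\}&=\R^d\times\mathfrak{sl}_d,\tag{H1}\\
\{(V(x),V(x')):V\in\mathfrak g_y\}&=\R^d\times\R^d.\tag{H2}
\end{align}
Both examples satisfy these conditions, see Appendix \ref{s:app}.

We write $S^\kappa_t$ for the solution operator of either equation, restricted to data with zero mean, and $\E_y$ for the expectation when $Y_0=y$. For $\kappa\geq0$ and $s\in\R$, the mean-square growth rate is
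\begin{equation}\label{rate}
\gamma(\kappa,s)=\lim_{t\to\infty}\frac1t\log a_t(\kappa,s),\qquad
a_t(\kappa,s)=\sup_{y}\ \sup_{\|f\|_{H^{-s}}=1}\E_y\|S_t^\kappa f\|_{H^{-s}}^2 .
\end{equation}
The limit exists because $a_t$ is submultiplicative by the Markov property. If $\kappa>0$, parabolic smoothing makes the rate independent of $s$, and we call it $\gamma(\kappa)$.

Finally, let $\varphi_t$ be the flow of $u$ and $A_t=D\varphi_t(x)$, with $x$ and $Y_0$ independent and uniformly distributed. We denote by $\sigma_1\ge\dots\ge\sigma_d$ the singular values of a matrix, and by $\lambda_1\ge\dots\ge\lambda_d$ the Lyapunov exponents of $A_t$. Our first result concerns the magnetic field.

\begin{theorem}[Magnetic fields]\label{T:B}
For the induction equation \eqref{ind}, the limit $\gamma_*=\lim_{\kappa\to0}\gamma(\kappa)$ exists, and
\[
\gamma_*=\inf_{s\in\R}\gamma(0,s)\ \ge\ \gl:=\lim_{n\to\infty}\frac1n\log\E\min\Big\{\frac{\sigma_1(A_n)}{\sigma_2(A_n)},\frac{\sigma_2(A_n)}{\sigma_3(A_n)}\Big\}.
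\]
Moreover, $\gl\ge\min\{\lambda_1-\lambda_2,\lambda_2-\lambda_3\}>0$. In particular, the flow is a fast dynamo in mean square.
\end{theorem}

Growth of the mean magnetic energy is the subject of the theory of small-scale dynamos. It goes back to Kazantsev \cite{Kaz}, who treated isotropic velocity fields that are white in time; see \cite{BR} for rigorous work on that model. For finite correlation times, Zeldovich, Ruzmaikin, Molchanov and Sokoloff \cite{ZRMS} and Chertkov, Falkovich, Kolokolov and Vergassola \cite{CFKV} replaced the velocity by a linear field. The ratios of singular values in Theorem \ref{T:B} are the amplification factors found in this approximation. However, the approximation breaks down after a time of order $|\log\kappa|$, when the field becomes correlated over the scale of the flow, whereas \eqref{rate} takes $t\to\infty$ first. Theorem \ref{T:B} shows that the predicted rate survives as a lower bound. The identity $\gamma_*=\inf_s\gamma(0,s)$ is a mean-square version of the flux conjecture of Finn and Ott \cite{FO}, according to which the limiting rate can be read off from weak measurements of the ideal field.

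The existence of fast dynamos has recently been addressed by explicit constructions, see for instance \cite{CSV1,Rowan,CSV2}. These give pathwise growth for velocity fields that are designed for the purpose. For randomised ABC flows, growth was established in \cite{CN} in the ideal case $\kappa=0$. To our knowledge, Theorem \ref{T:B} is the first result that derives fast dynamo action, and the value of the limiting rate, from a nondegeneracy condition alone. No parameter has to be tuned, and neither isotropy nor helicity is needed. We stress that it is a statement about the mean energy. We do not prove almost sure growth.

The same argument determines the decay rate of a passive scalar.

\begin{theorem}[Passive scalars]\label{T:S}
For the passive scalar equation \eqref{sca}, the limit $\gamma_*=\lim_{\kappa\to0}\gamma(\kappa)$ exists, and
\[
\gamma_*=\inf_{s\in\R}\gamma(0,s)\ \ge\ \gl:=\lim_{n\to\infty}\frac1n\log\E\prod_{i=1}^d\min\{1,\sigma_i(A_n)\}\ \ge\ -\sum_{\lambda_i>0}\lambda_i .
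\]
Furthermore, both here and in Theorem \ref{T:B}, one of the following holds.
\begin{enumerate}
\item Local control: $\gamma_*=\gl$.
\item Global control: $\gamma_*>\gl$ and $\gamma(0,s)=\gamma_*$ for all $s$ in a nonempty open interval. For such $s$ and large $n$, the number $e^{n\gamma_*}$ is an isolated eigenvalue of the non-diffusive two-point operator $T_0$ defined in \eqref{T}.
\end{enumerate}
\end{theorem}

Thus the limiting rate of enhanced dissipation equals the best mean-square mixing rate. That the decay rate should have a limit was suggested by Pierrehumbert's simulations \cite{Pie}. Lagrangian stretching theories \cite{AFOG,BF} predict the value $\gl$. Haynes and Vanneste \cite{HV} found by formal asymptotics that the variance decays either at this rate or at a slower rate set by a discrete eigenvalue. The rigorous results that we know of give bounds only. Diffusivity-independent upper bounds on the scalar were obtained in \cite{BBPS,CIS,NFS}. For lower bounds, which are related to the Batchelor scale, see \cite{Stacy} and the references there.

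Our method builds on the main idea of \cite{NFS}. There, the two-point function is studied as the solution of a deterministic hypoelliptic equation, and commutators of the phase diffusion with the advection recover all spatial derivatives, with weights that vanish linearly on the diagonal. In \cite{NFS}, this structure yields a spectral gap. We use it for the opposite purpose, namely to prove that the spectrum reaches far enough to the right.

\begin{remark}
The rate $\gamma(\kappa)$ is attained by natural initial data. Let $Y$ be stationary and let $f$ be an independent admissible Gaussian field with covariance $(1-\Delta)^{-M}$, where $M>d/2$. Then $\E\|S^\kappa_nf\|_{L^2}^2$ is bounded above by $Ca_n(\kappa,0)$ and below by $\E\|S_n^\kappa\|_{H^M\to L^2}^2$. The latter is at least $c_\kappa a_{n+1}(\kappa,0)$, because $S_1^\kappa$ maps $L^2$ to $H^M$ and $Y_1$ has a bounded density.
\end{remark}

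We prove both theorems at once, setting $j=1$ for magnetic fields and $j=0$ for scalars. We write $\eps=\sqrt\kappa\le1/2$ and $L=\log(1/\eps)$. Constants may depend on $U$ and $\nu$, but they depend on $\kappa$ or on the time $n$ only where this is indicated.

\emph{Outline.} Section \ref{s:str} introduces the two-point equation and reduces the theorems to a trace estimate and three propositions. The trace estimate is derived in Section \ref{s:tr}, and the propositions are proved in Section \ref{s:dyn}. Appendix \ref{s:app} verifies the bracket conditions for the examples.

\section{Strategy: Counting eigenvalues}\label{s:str}

Let $\varphi_t^\beta$ be the flow of $\mathrm dX_t=u(t,X_t)\dd t+\sqrt{2\kappa}\dd\beta_t$, where $\beta$ is a Brownian motion independent of $Y$. The Feynman--Kac formula reads
\begin{equation}\label{FK}
S_t^\kappa f=\E_\beta(\varphi^\beta_t)_*f,\qquad \varphi_*\theta=\theta\circ\varphi^{-1},\qquad \varphi_*B=(D\varphi\, B)\circ\varphi^{-1}.
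\end{equation}
It extends $S_t^\kappa$ to all functions and all vector fields, without constraints on the mean or the divergence. Since the noise is additive, all derivatives of $\varphi_t^\beta$ and of its inverse are bounded by deterministic constants on bounded time intervals.

If $Y$ is stationary and $f$ is a solution, the two-point function $F(t,x,x',y)=\E[f(t,x)\otimes f(t,x')\,|\,Y_t=y]$ solves
\begin{equation}\label{2pt}
\begin{split}
\partial_tF+U(x,y)\cdot\nabla_xF+U(x',y)\cdot\nabla_{x'}F&=\nu\Delta_yF+\kappa(\Delta_x+\Delta_{x'})F\\
&\quad+j\,\big(D_xU(x,y)\otimes1+1\otimes D_xU(x',y)\big)F .
\end{split}
\end{equation}
We let $\cP_t$ be the semigroup of \eqref{2pt} on square-integrable functions of $\zeta=(x,x',y)$, with values in $\mathbb C$ or $\mathbb C^3\otimes\mathbb C^3$. Explicitly,
\begin{equation}\label{P}
(\cP_tF)(\cdot,\cdot,y)=\E\big[(S_t^\kappa\otimes S^\kappa_t)F(\cdot,\cdot,Y_0)\,\big|\,Y_t=y\big].
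\end{equation}

We need to produce a large eigenvalue of $\cP_1$. As this operator is far from normal, approximate eigenfunctions do not suffice, and we work with traces. For $A\in\SL_d$, we set
\begin{equation}\label{Theta}
\Theta(A)=\big(\sigma_1\min\{1,\sigma_2\}\big)^{2j}\prod_{i=1}^d\min\{1,\sigma_i\}.
\end{equation}
If $j=1$, distinguishing the cases $\sigma_2\ge1$ and $\sigma_2\le 1$ shows that $\Theta=\min\{\sigma_1/\sigma_2,\sigma_2/\sigma_3\}$. Hence $\gl$ is the growth rate of $\E\,\Theta(A_n)$ in both theorems. The central estimate is the following.

\begin{theorem}\label{T:tr}
There exist constants $C,c>0$ and an integer $n_0$ such that the Hilbert--Schmidt norm of $\cP_1$ satisfies
\[
\|\cP_1\|_{\mathrm{HS}}^2\le CL,
\]
and such that, for every integer $n>n_0$,
\[
\lim_{\kappa\to0}\frac{\tr\cP_n}{L}\ge c\,\E\,\Theta(A_{n-n_0}).
\]
\end{theorem}

\begin{remark}
There are about $L$ dyadic scales between the diffusive length $\eps$ and the size of the torus. The commutators show that each scale accounts for a bounded number of eigenvalues, and each scale contributes the same amount to the trace. The factor $L$ therefore cancels, which allows us to take $\kappa\to0$ before $n\to\infty$. This resembles the use of traces in the study of large non-Hermitian Toeplitz matrices \cite{SS}.
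\end{remark}

To compare $\gl$ with the non-diffusive rates, we use a moment Lyapunov function in the spirit of \cite{BS}. For unit vectors $k\perp b$, let
\[
w_s(A;k,b)=|Ab|^{2j}|A^{-T}k|^{-2s},\qquad m_n(s)=\sup_{x,y,k,b}\E_y\,w_s(D\varphi_n(x);k,b).
\]
For $j=0$, the vector $b$ is omitted.

\begin{proposition}\label{P:loc}
The limits $\Lambda(s)=\lim_n\frac1n\log m_n(s)$ and $\gl=\lim_n\frac1n\log\E\,\Theta(A_n)$ exist. The function $\Lambda$ is convex and analytic, and $\inf_s\Lambda(s)=\gl$. The Lyapunov exponents are distinct, and $\gl$ obeys the lower bounds stated in Theorems \ref{T:B} and \ref{T:S}.
\end{proposition}

The next proposition is the consequence of Theorem \ref{T:tr} that we are after.

\begin{proposition}\label{P:low}
It holds that $\liminf_{\kappa\to0}\gamma(\kappa)\ge\gl$.
\end{proposition}

The last one says that growth beyond the local rate is stable under diffusion.

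\begin{proposition}\label{P:stab}
For every $s\in\R$, it holds that $\limsup_{\kappa\to0}\gamma(\kappa)\le\gamma(0,s)$. If $\gamma(0,s)>\Lambda(s)$, then $\gamma(\kappa)\to\gamma(0,s)$, and $e^{n\gamma(0,s)}$ is an isolated eigenvalue of $T_0$ for large $n$.
\end{proposition}

\section{The trace estimate}\label{s:tr}

This section contains the proof of Theorem \ref{T:tr}. Let $\zeta_t=(X_t,X_t',Y_t)$ be the two-point process, in which the two particles are driven by independent copies of $\beta$. Let $J_t$ and $J'_t$ be the derivatives of their flows, replaced by $1$ if $j=0$. By \eqref{FK} and \eqref{P}, we have $(\cP_tF)(\zeta')=\int G_t(\zeta,\zeta')F(\zeta)\dd\zeta$, where the kernel is defined by
\[
\int G_t(\zeta,\zeta')\psi(\zeta')\dd\zeta'=\E_\zeta\big[(J_t\otimes J_t')\,\psi(\zeta_t)\big].
\]
For $\kappa,t>0$, this kernel is smooth. The process $\zeta_t$ preserves the Lebesgue measure and $|J_t|,|J_t'|\le Ce^{Ct}$. Therefore
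\begin{equation}\label{L1}
\int|G_t(\zeta,\zeta')|\dd\zeta+\int|G_t(\zeta,\zeta')|\dd\zeta'\le Ce^{Ct}.
\end{equation}

Near the diagonal, we use the coordinates $(x,\xi,y)$ given by $x'=x+r\xi$, where $r$ is a length scale. In these coordinates the kernel becomes $r^dG_t$.

\begin{lemma}\label{L:ker}
For every integer $n\ge1$ and every $\zeta=(x,x',y)$,
\[
|G_n(\zeta,\zeta')|\le C_n\big(\dist(x,x')+\eps\big)^{-d}.
\]
Moreover, for $\eps\le r\le1/2$, the rescaled kernel $r^dG_n$ has Lipschitz constant at most $C_n$ in the rescaled variables, on the set where $1/2\le|\xi|,|\xi'|\le2$.
\end{lemma}

The limit $r\to0$ is described by the linearised flow. We fix the compact set
\[
\cK=\{g\in\SL_d:\|g\|\le 8d,\ \|g^{-1}\|\le8d\}
\]
and write $\mathrm dg$ for the Haar measure.

\begin{lemma}\label{L:pos}
For $t>0$ and $Y_0=y$, the triple $(\varphi_t(x),Y_t,D\varphi_t(x))$ has a density $p_t(x,y;x_1,y_1,g)$, which is smooth in all variables and compactly supported in $g$. There exist an integer $n_0\geq1$ and $c>0$ such that $p_{n_0}\ge c$ whenever $g\in\cK$.
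\end{lemma}

Both lemmas are proved in Subsection \ref{ss:com}. For $\eta\neq0$, the map $g\mapsto g\eta$ is a submersion onto $\R^d\setminus\{0\}$, so the measures $\delta(g\eta-\xi)\dd g$ on its fibres are well defined. Let $\Gamma\subset\SL_d$ be the stabiliser of $e_1$, which is unimodular. If $h_1,h_2\in\SL_d$ satisfy $h_1e_1=\xi$ and $h_2e_1=\eta$, then, for a suitable normalisation of the Haar measure on $\Gamma$,
\begin{equation}\label{fibre}
\int_{\SL_d}\psi(g)\,\delta(g\eta-\xi)\dd g=\int_\Gamma\psi(h_1qh_2^{-1})\dd q .
\end{equation}

\begin{lemma}\label{L:tr}
For every integer $n\ge2$, the quotient $L^{-1}\tr\cP_n$ converges, as $\kappa\to0$, to
\begin{equation}\label{cn}
c_n=\int_{\T^d\times\T^m}\int_{\mathbb S^{d-1}}\int_{\SL_d}p_n(x,y;x,y,g)\,(\tr g)^{2j}\,\delta(g\omega-\omega)\dd g\dd\omega\dd(x,y).
\end{equation}
\end{lemma}

The proof is given in Subsection \ref{ss:tr}. The coefficient $c_n$ is an average over closed orbits that have the Floquet multiplier $1$. Its integrand is nonnegative, even for magnetic fields. The cancellations caused by folding thus do not affect the leading term of the trace.

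\subsection{The commutators}\label{ss:com}

We use H\"ormander's subelliptic estimate \cite{H67} in its uniform form, see \cite[Chapter 5]{BB}. Let $P=Z_0+\sum_{i\ge1}Z_i^2$, where the vector fields range over a compact subset of $C^\infty(\mathcal O)$, and suppose that for each member of the family, the fields and their iterated commutators span the tangent space at every point of $\mathcal O$. Given $\mathcal O'\Subset\mathcal O$, there is $\delta>0$ such that
\[
\|\chi f\|_{H^{\tau+\delta}}\le C\big(\|\chi'Pf\|_{H^\tau}+\|\chi'f\|_{H^\tau}\big)
\]
for all $\tau\in\R$ and all cut-offs $\chi,\chi'\in C_c^\infty(\mathcal O')$ with $\chi'=1$ near the support of $\chi$. The constant depends on $\tau,\chi,\chi'$, and is uniform over the family.

Suppose that a smooth vector-valued function solves $Pf=Mf$, where the matrix $M$ ranges over a bounded subset of $C^\infty$. Applying the estimate to each component, and iterating from the embedding of $L^1$ into a negative Sobolev space, we obtain
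\begin{equation}\label{int}
\|f\|_{C^1(\mathcal O')}\le C\|f\|_{L^1(\mathcal O)} .
\end{equation}

\begin{proof}[Proof of Lemma \ref{L:ker}]
For a vector field $V$ on $\T^d$, the operator $V(x)\cdot\nabla_x+V(x')\cdot\nabla_{x'}$ becomes
\[
V^{(r)}=V(x)\cdot\nabla_x+\frac{V(x+r\xi)-V(x)}{r}\cdot\nabla_\xi
\]
in the rescaled variables. It extends smoothly to $r=0$, where $V^{(0)}=V\cdot\nabla_x+(DV\xi)\cdot\nabla_\xi$. With $\mu=\eps/r$, the generator of the two-point process is
\[
U^{(r)}+\nu\Delta_y+\sum_{i=1}^d(\mu r\,\partial_{x_i}-\mu\,\partial_{\xi_i})^2+\mu^2\Delta_\xi .
\]
The kernel solves the backward equation in $\zeta$ and the forward equation in $\zeta'$. Both are of the form $Pf=Mf$, with $Z_0=\pm U^{(r)}-\partial_t$. For $y$-dependent fields $V$ and $V'$, we have
\[
[\partial_{y_i},V^{(r)}]=(\partial_{y_i}V)^{(r)},\qquad [V^{(r)},V'^{(r)}]=[V,V']^{(r)} .
\]
Hence the commutators produce $V^{(r)}$ for all $V\in\mathfrak g_y$. The fields $\partial_{y_i}$ and $Z_0$ supply the directions $y$ and $t$. We check that the remaining directions are spanned in three regions.

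\emph{The shells.} Let $1/4<|\xi|<4$ and $(r,\mu)\in[0,1/2]\times[0,1]$. The fields $V^{(r)}$ span the $(x,\xi)$ directions by (H2) if $r>0$. If $r=0$, they do so by (H1), because $\mathfrak{sl}_d\,\xi=\R^d$.

\emph{The core.} Let $|\xi|<4$, $r=\eps\in[0,1/2]$ and $\mu=1$. The fields $\partial_{\xi_i}$ are among the $Z_i$, and the $x$ directions are provided by (H1).

\emph{The exterior.} On $\{\dist(x,x')>1/4\}$, we keep the original variables, let $\eps\in[0,1/2]$, and use (H2).

In each case the parameters range over a compact set, so \eqref{int} applies uniformly on the time interval $(n-\frac12,n+\frac12)$. By \eqref{L1}, the $L^1$ norm of $r^dG_t$ with respect to the rescaled variables of either argument is at most $C_n$. Hence $r^dG_n$ and its gradient in that argument are bounded by $C_n$ on $\{1/2\le|\xi|\le2\}$ for the shells, and on $\{|\xi|\le2\}$ for the core, uniformly in the other argument. Likewise, $|G_n|\le C_n$ on $\{\dist(x,x')\ge1/2\}$. Both statements follow.
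\end{proof}

\begin{proof}[Proof of Lemma \ref{L:pos}]
The triple is a diffusion on $N=\T^d\times\T^m\times\SL_d$ with generator $\widehat U+\nu\Delta_y$, where $\widehat V=V(x)\cdot\nabla_x+(DV(x)g)\cdot\nabla_g$. The map $V\mapsto\widehat V$ preserves brackets. By (H1) and H\"ormander's theorem, the diffusion has a smooth transition density $\hat p_t(a,a')$. It preserves the product of the Lebesgue and Haar measures, it commutes with right multiplication in $g$, and $g$ moves at bounded speed. This gives the first statement.

We claim that for every compact $N_0\subset N$ there is an integer $T$ such that, starting from any point of $N_0$, the diffusion is in any given neighbourhood of any point of $N_0$ at time $T$ with positive probability. To see this, take $\psi\in C^\infty(\T^m)$ with $|\psi|\le1$ and zero mean, and set
\[
V_\psi=(2\pi)^{-m}\int U(\cdot,y)\psi(y)\dd y=(2\pi)^{-m}\int U(\cdot,y)(1+\psi(y))\dd y .
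\]
The second identity holds because $U$ has zero mean in $y$. The family $\{V_\psi\}$ is symmetric and contains $0$, and the closure of its span in $C^\infty$ contains all fields $\partial_y^\alpha U(\cdot,y)$. By (H1), the lifts $\widehat V_\psi$ are therefore bracket generating on the connected manifold $\T^d\times\SL_d$. By the Chow--Rashevskii theorem and compactness, any two points of a given compact set are joined by a concatenation of their flows, of a fixed total duration $T$.

Each $V_\psi$ is an average of the fields $U(\cdot,y)$ against a probability density. The concatenation is thus a limit of trajectories of $\widehat U(\cdot,y(t))$, for rapidly oscillating continuous paths $y(t)$ with prescribed endpoints. The law of $Y$ charges every uniform neighbourhood of such a path, which proves the claim.

Now let $a$ have matrix component $I$, and let $a'$ have matrix component in $\cK$. The continuous functions $\hat p_1(a,\cdot)$ and $\hat p_1(\cdot,a')$ have integral one, and they are supported in a fixed compact set $N_0$. The claim and the Chapman--Kolmogorov equation give $\hat p_{T+2}(a,a')>0$. We set $n_0=T+2$ and conclude by compactness.
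\end{proof}

\subsection{Asymptotics of the trace}\label{ss:tr}

\begin{proof}[Proof of Lemma \ref{L:tr}]
We have $\tr\cP_n=\int\tr G_n(\zeta,\zeta)\dd\zeta$. By Lemma \ref{L:ker}, the regions $\dist(x,x')\le\eps$ and $\dist(x,x')\ge1/2$ contribute at most $C_n$. In the remaining region, we write $x'=x+r\omega$ with $|\omega|=1$, so that
\begin{equation}\label{polar}
\tr\cP_n=\int_\eps^{1/2}I(r,\eps/r)\,\frac{\mathrm dr}r+O_n(1),\qquad I(r,\mu)=\int r^d\tr G_n(\zeta,\zeta)\dd\omega\dd(x,y).
\end{equation}
The same lemma gives $|I|\le C_n$.

Let $(r,\mu)\to(0,0)$, and start the two-point process at $(x,x+r\xi,y)$. With $g=D\varphi_n(x)$, Gronwall's inequality yields
\[
\Big(X_n,\ \frac{X_n'-X_n}{r},\ J_n\otimes J_n'\Big)\to\big(\varphi_n(x),\ g\xi,\ (g\otimes g)^j\big)
\]
in probability. Consequently, $r^dG_n$ converges weakly in its second argument $(x_1,\xi',y_1)$ to the continuous kernel
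\[
\int p_n(x,y;x_1,y_1,g)\,(g\otimes g)^j\,\delta(g\xi-\xi')\dd g .
\]
By the Lipschitz bound of Lemma \ref{L:ker}, the convergence is uniform for $|\xi|=|\xi'|=1$. Since $\tr(g\otimes g)=(\tr g)^2$, it follows that $I(r,\mu)\to c_n$.

For fixed $R$, the part of the integral in \eqref{polar} outside $R\eps<r<1/R$ is $O_n(\log R)$. We divide by $L$, and let first $\kappa\to0$ and then $R\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{T:tr}}

Lemma \ref{L:ker} and \eqref{L1} give
\[
\|\cP_1\|_{\mathrm{HS}}^2=\iint|G_1|^2\dd\zeta'\dd\zeta\le C\int\big(\dist(x,x')+\eps\big)^{-d}\dd\zeta\le CL .
\]
In view of Lemma \ref{L:tr}, it remains to bound $c_n$ from below. Let $n>n_0$ and $A=A_{n-n_0}$. We use the last $n_0$ units of time to close the orbit. By the Markov property and Lemma \ref{L:pos},
\[
p_n(x,y;x,y,g)\ge c\,\E_y\mathbf 1_\cK\big(g\,D\varphi_{n-n_0}(x)^{-1}\big).
\]
The expression $\delta(g\xi-\xi)$ is homogeneous of degree $-d$ in $\xi$. We may thus replace the sphere in \eqref{cn} by the annulus $\mathcal A=\{1/2\le|\xi|\le\sqrt d\}$, at the price of a constant. Substituting $g=hA$, we find
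\begin{equation}\label{cn2}
c_n\ge c\,\E\int_{\mathcal A}\Psi(A,\xi)\dd\xi,\qquad \Psi(A,\xi)=\int_\cK(\tr hA)^{2j}\,\delta(hA\xi-\xi)\dd h .
\end{equation}

Suppose that both $\xi$ and $\eta=A\xi$ belong to $\mathcal A$. In \eqref{fibre}, we choose $h_1$ and $h_2$ with $\|h_i^{\pm1}\|\le2\sqrt d$, and we restrict the integral to $\Gamma_0=\{q\in\Gamma:\|q^{\pm1}\|<2\}$. Then $h=h_1qh_2^{-1}\in\cK$. For $j=0$, this shows that $\Psi\ge c$.

Let $j=1$. The matrices $q$ and $h_2^{-1}Ah_1$ fix $e_1$, so they are block triangular. If $\bar q$ and $\bar A$ are their lower right $2\times2$ blocks, then $\tr hA=1+\tr\bar q\bar A$. The set $\Gamma_0$ is invariant under multiplication by $\operatorname{diag}(1,-1,-1)$, which changes the sign of $\bar q$. Also, the blocks $\bar q$ fill an open subset of $\SL_2$, which spans the space of all $2\times2$ matrices. Therefore
\[
\Psi(A,\xi)\ge\int_{\Gamma_0}\big(1+(\tr\bar q\bar A)^2\big)\dd q\ge c\,\|\bar A\|^2 .
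\]
Up to the bounded changes of basis $h_1$ and $h_2$, the block $\bar A$ is the map $\R^3/\R\xi\to\R^3/\R\eta$ induced by $A$. Its transpose is the restriction of $A^T$ to $\eta^\perp$. In both cases, we have thus shown that
\begin{equation}\label{Psi}
\Psi(A,\xi)\ge c\,\big\|A^T|_{\eta^\perp}\big\|^{2j}.
\end{equation}

We choose orthonormal bases in the domain and the range such that $A=\operatorname{diag}(\sigma_i)$, and we consider those $\xi$ for which $\eta=A\xi$ lies in the box
\begin{equation}\label{box}
\mathcal B=\prod_{i=1}^d\Big[\tfrac12\min\{1,\sigma_i\},\ \min\{1,\sigma_i\}\Big].
\end{equation}
Since $\sigma_1\ge1\ge\sigma_d$, both $\eta$ and $\xi$ belong to $\mathcal A$. Since $\det A=1$, these $\xi$ form a set of volume $2^{-d}\prod_i\min\{1,\sigma_i\}$. If $j=1$, the vector $b=(\eta_2,-\eta_1,0)$ is orthogonal to $\eta$, has length at most $\sqrt2$, and satisfies $|A^Tb|\ge\frac12\sigma_1\min\{1,\sigma_2\}$. Inserting this into \eqref{Psi} and \eqref{cn2} yields $c_n\ge c\,\E\,\Theta(A)$. \qed

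\section{Dynamo action and scalar decay}\label{s:dyn}

We begin with the properties of the local rate.

\begin{proof}[Proof of Proposition \ref{P:loc}]
\emph{The function $\Lambda$.} A matrix $A\in\SL_d$ acts on orthonormal pairs by
\[
A\cdot(k,b)=\Big(\frac{A^{-T}k}{|A^{-T}k|},\frac{Ab}{|Ab|}\Big),
\]
and $w_s$ is a multiplicative cocycle for this action. Hence the operators
\[
\mathcal T_s^n\psi(x,y,k,b)=\E_y\big[w_s(D\varphi_n(x);k,b)\,\psi\big(\varphi_n(x),Y_n,D\varphi_n(x)\cdot(k,b)\big)\big]
\]
form a semigroup on the continuous functions on a compact manifold, and they depend analytically on $s$. Rotations belong to $\cK$ and act transitively. By Lemma \ref{L:pos}, the kernel of $\mathcal T_s^{n_0}$ is therefore continuous and strictly positive.

By the Perron--Frobenius theorem for such kernels, $\mathcal T_s^{n_0}$ has a simple dominant eigenvalue $e^{n_0\Lambda(s)}$ with a positive eigenfunction. It follows that $\Lambda$ is analytic, and that $\mathcal T_s^n1$ is uniformly comparable to $e^{n\Lambda(s)}$, with constants depending on $s$. In particular, this applies to $m_n(s)$ and to
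\[
M_n(s)=\E\int w_s(A_n;k,b)\dd(k,b),
\]
where $\mathrm d(k,b)$ is the rotation-invariant probability measure. Convexity follows from H\"older's inequality.

\emph{The infimum of $\Lambda$.} Let $A=\operatorname{diag}(\sigma_i)$. By homogeneity, we may let $k$ range over an annulus instead of the sphere. If $j=1$, the average of $|Ab|^2$ over unit vectors $b\perp k$ is
\begin{equation}\label{avg}
\frac1{2|k|^2}\sum_{i\ne l}\sigma_i^2k_l^2 .
\end{equation}
On the box \eqref{box}, both $|k|$ and $|A^{-T}k|$ are of order one, and \eqref{avg} is at least $c\,\sigma_1^2\min\{1,\sigma_2\}^2$. Thus $\E\,\Theta(A_n)\le C_sM_n(s)$, and
\[
\limsup_n\frac1n\log\E\,\Theta(A_n)\le\inf_s\Lambda(s).
\]

Conversely, let $R\geq1$. If $1\le|k|\le2$ and $|A^{-T}k|\le2R$, then $|k_i|\le2R\min\{1,\sigma_i\}$ for all $i$. For $j=1$, the quantity \eqref{avg} is then at most $CR^2\sigma_1^2\min\{1,\sigma_2\}^2$. Hence
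\begin{equation}\label{up}
\int|Ab|^{2j}\,\mathbf 1_{\{|A^{-T}k|\le R\}}\dd(k,b)\le CR^{d+2}\,\Theta(A).
\end{equation}
Since $\Theta(A_n)\ge e^{-Cn}$, the convex function $\Lambda$ is bounded below. Given $\delta>0$, we can therefore find $s$ with $|\Lambda'(s)|<\delta':=\delta/(1+|s|)$.

Consider the probability measure with density $w_s(A_n;k,b)/M_n(s)$, and let $\ell_n=\log|A_n^{-T}k|$. Under this measure, the mean of $e^{-2h\ell_n}$ is $M_n(s+h)/M_n(s)$. Chebyshev's inequality with small $h$ of either sign shows that $\ell_n/n\to-\Lambda'(s)/2$ in probability. For large $n$, the event $|\ell_n|\le\delta'n$ thus has probability at least $1/2$. By \eqref{up} with $R=e^{\delta n}$,
\[
M_n(s)\le Ce^{(d+4)\delta n}\,\E\,\Theta(A_n).
\]
As $\delta$ is arbitrary, the limit $\gl$ exists and equals $\inf\Lambda$.

\emph{The Lyapunov exponents.} We observe the chain $(\varphi_t(x),Y_t)$ and its matrix increments at multiples of $n_0$. By Lemma \ref{L:pos}, we can construct it so that at each step, independently and with a fixed positive probability, a regeneration occurs. At a regeneration, the new state is uniform on $\T^d\times\T^m$ and the increment is uniform on $\cK$, independently of each other and of the past.

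In particular, the chain is ergodic. The products of the increments between consecutive regenerations are independent and identically distributed, with integrable logarithmic norm, and the support of their law contains $\cK$. A theorem of Gol'dsheid and Margulis \cite{GM} states that such a sequence has distinct Lyapunov exponents if the support generates a Zariski dense subsemigroup of $\SL_d(\R)$. This is the case here, because $\cK$ has nonempty interior. The exponents $\lambda_i$ differ from those of the sequence by a common positive factor, so they are distinct.

Finally, $\frac1n\log\sigma_i(A_n)\to\lambda_i$ almost surely and boundedly. Jensen's inequality gives $\gl\ge\lim_n\frac1n\E\log\Theta(A_n)$. This limit is $\min\{\lambda_1-\lambda_2,\lambda_2-\lambda_3\}$ for $j=1$. For $j=0$, it is $\sum_{\lambda_i<0}\lambda_i=-\sum_{\lambda_i>0}\lambda_i$.
\end{proof}

We now convert the trace estimate into a bound on the growth rate.

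\begin{proof}[Proof of Proposition \ref{P:low}]
Let $\mathcal V$ be the space of mean-zero $L^2$ functions if $j=0$, and the space of all $L^2$ vector fields if $j=1$. Let $\bar a_n$ and $\bar\gamma(\kappa)$ be defined as in \eqref{rate}, with $s=0$ and $f\in\mathcal V$. We denote by $\bar\cP_t$ the restriction of $\cP_t$ to the invariant subspace $\mathcal V\otimes\mathcal V\otimes L^2(\T^m)$.

For $j=1$, we have $\bar\cP_t=\cP_t$. For $j=0$, the orthogonal complement of the subspace splits into two invariant subspaces, of functions independent of $x'$ and of $x$, respectively. On these, $\cP_t$ acts as the one-point semigroup. The kernel of that semigroup at time one is bounded uniformly in $\kappa$, as is seen by integrating out the second particle in Lemma \ref{L:ker}, with $\dist(x,x')=1$. In both cases, therefore, $\tr\bar\cP_n=\tr\cP_n+O(1)$ for $n\ge2$.

Suppose that $\bar\cP_1F=zF$ with $z\ne0$ and $F\neq0$. Then $F$ is smooth. Viewed as an integral kernel in $(x,x')$, it has a trace norm $\|F(y)\|_1$ that is bounded in $y$. We insert the singular value decomposition of $F(Y_0)$ into \eqref{P} and apply the Cauchy--Schwarz inequality. This gives
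\[
|z|^n\int\|F(y)\|_1\dd y\le C\bar a_n\sup_y\|F(y)\|_1 ,
\]
and hence $|z|\le e^{\bar\gamma(\kappa)}$.

Let $z_i$ be the eigenvalues of $\bar\cP_1$, repeated according to algebraic multiplicity. Lidskii's theorem states that $\tr\bar\cP_n=\sum_iz_i^n$ for $n\ge2$, and Weyl's inequality states that $\sum_i|z_i|^2\le\|\bar\cP_1\|_{\mathrm{HS}}^2$; see \cite{Simon}. By Theorem \ref{T:tr},
\[
|\tr\bar\cP_n|\le CL\,e^{(n-2)\bar\gamma(\kappa)},
\]
where $C$ does not depend on $n$. Dividing by $L$ and using Theorem \ref{T:tr} again, we obtain
\[
c\,\E\,\Theta(A_{n-n_0})\le C\exp\Big((n-2)\liminf_{\kappa\to0}\bar\gamma(\kappa)\Big)
\]
for all large $n$. Letting $n\to\infty$ gives $\liminf_{\kappa\to0}\bar\gamma(\kappa)\ge\gl$. This settles the case $j=0$.

For $j=1$, we know that $\gl>0$, so it suffices to show that $\bar\gamma(\kappa)\le\max\{\gamma(\kappa),0\}$. Let $B(t)=S^\kappa_tB_0$ with $\|B_0\|_{L^2}=1$. The divergence of $B$ solves \eqref{sca}, so its $L^2$ norm is at most $C_\kappa$ for $t\ge1$. Moreover, $\frac{\mathrm d}{\mathrm dt}\int B=-\int u\,\nabla\cdot B$. If $\Pi$ is the orthogonal projection onto divergence-free fields with zero mean, it follows that $\|(1-\Pi)B(t)\|_{L^2}\le C_\kappa(1+t)$ for every realisation. Writing $S_{i,n}$ for the solution operator from time $i$ to time $n$, we have
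\[
\Pi B(n)=S_{0,n}\Pi B_0+\sum_{i=0}^{n-1}S_{i+1,n}\,\Pi\, S_{i,i+1}(1-\Pi)B(i).
\]
The Markov property now yields $\bar a_n^{1/2}\le C_\kappa(1+n)\sum_{i\le n}a_i(\kappa,0)^{1/2}$, as required.
\end{proof}

We turn to the stability statement. Estimating averaged negative Sobolev norms through principal symbols is an idea of \cite{BFPS,DD}, and the persistence of isolated eigenvalues is in the spirit of \cite{KL}. Here, positivity allows for a short direct argument.

\begin{proof}[Proof of Proposition \ref{P:stab}]
We fix $s$ and $n$. Let $\cH$ be the complex Hilbert space of mean-zero elements of $H^{-s}$, taken divergence free if $j=1$. For a bounded measurable map $Q$ from $\T^m$ to the operators on $\cH$, we define
\begin{equation}\label{T}
(T_\kappa Q)(y)=\E_y\big[(S_n^\kappa)^*\,Q(Y_n)\,S_n^\kappa\big].
\end{equation}
The operator $T_\kappa$ preserves the order of self-adjoint operators, and $\sup_y\|T_\kappa^iI(y)\|=a_{ni}(\kappa,s)$. We regard $T_0$ as an operator on the Banach space $\mathcal C$ of norm-continuous maps with values in the compact operators. We abbreviate $a_n=a_n(0,s)$ and $m_n=m_n(s)$.

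\emph{Step 1: Dependence on $\kappa$.} We recall two facts on pseudodifferential operators, see \cite[Section 18.1]{H3}. First, if $\varphi$ is a volume-preserving diffeomorphism, the quadratic form $\|\varphi_*f\|_{H^{-s}}^2$ is given by a classical pseudodifferential operator of order $-2s$ with principal symbol
\[
|D\varphi(x)^{-T}k|^{-2s}\,\big(D\varphi(x)^TD\varphi(x)\big)^j .
\]
Its symbol seminorms, and hence the operator itself in the norm of maps $H^{-s}\to H^s$, depend continuously on $\varphi\in C^\infty$. Second, the norm of a classical operator of order zero modulo compact operators is the supremum of the norm of its principal symbol.

The maps $\varphi_n^\beta$ lie in a compact subset of $C^\infty$, and they converge to $\varphi_n$ in $\beta$-probability as $\kappa\to0$, uniformly in $Y$. By \eqref{FK}, Jensen's inequality and the first fact,
\begin{equation}\label{semi}
T_\kappa I\le T_0I+o(1)I ,
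\end{equation}
uniformly in $y$. Thus $\limsup_{\kappa\to0}\gamma(\kappa)\le\frac1n\log a_n$, and the first assertion follows as $n\to\infty$.

Applied to a fixed smooth function, $(S_n^\kappa)^*$ converges to $(S_n^0)^*$ uniformly in $Y$, and the limit depends continuously on $Y$. Approximating by operators of finite rank, we deduce that $T_0$ preserves $\mathcal C$ and that
\begin{equation}\label{conv}
\sup_y\|(T_\kappa K-T_0K)(y)\|\to0\qquad\text{for every }K\in\mathcal C .
\end{equation}

\emph{Step 2: Quasi-compactness.} The symbol of the Leray projection is the projection onto $k^\perp$. By the two facts above, $T_0I(y)$ is norm continuous in $y$ and has essential norm at most $m_n$. Hence there is a projection $\Pi_0$ onto finitely many Fourier modes such that
\begin{equation}\label{high}
\E_y\|S_n^0(1-\Pi_0)f\|_\cH^2\le2m_n\|f\|_\cH^2\qquad\text{for all $y$ and $f$}.
\end{equation}
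In particular,
\begin{equation}\label{LY}
T_0I\le4m_nI+K_1,\qquad K_1=2a_n\Pi_0\in\mathcal C .
\end{equation}
By \eqref{high} and the Cauchy--Schwarz inequality, $T_0$ differs from $K\mapsto\Pi_0(T_0K)\Pi_0$ by an operator of norm at most $2\sqrt{2m_na_n}$.

We show that this last map is compact on $\mathcal C$. Its matrix entries are $\E_y\la K(Y_n)S_n^0e,S_n^0e'\ra$, where $e$ and $e'$ are fixed Fourier modes. To compare the starting points $y$ and $y+h$, we replace $Y_t$ by $Y_t+(1-t/n)h$. This leaves $Y_n$ unchanged, and it changes $S_n^0e$ and $S_n^0e'$ by $o(1)$ as $h\to0$. By the Cameron--Martin formula, the law of the new path is $o(1)$-close in total variation to that of the Brownian motion started at $y+h$. The entries are therefore equicontinuous in $y$ for $\|K\|\le1$, and the Arzel\`a--Ascoli theorem applies.

Now assume that $\gamma(0,s)>\Lambda(s)$, and set $\rho_0=e^{n\gamma(0,s)}$. Since $a_n=\rho_0\,e^{o(n)}$ and $m_n=e^{n\Lambda(s)+o(n)}$, we have, for large $n$,
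\[
\rho_1:=\max\big\{4m_n,\ 2\sqrt{2m_na_n}\big\}<\rho_0 .
\]
Outside the disc of radius $\rho_1$, the spectrum of $T_0$ consists of isolated eigenvalues.

\emph{Step 3: A subsolution.} For real $\rho>\rho_1$ in the resolvent set of $T_0$, let
\[
Q_\rho=(T_0-\rho)^{-1}K_1-I .
\]
It is self-adjoint, and \eqref{LY} gives
\begin{equation}\label{sub}
T_0Q_\rho-\rho Q_\rho=K_1-T_0I+\rho I\ge(\rho-4m_n)I .
\end{equation}
We claim that $Q_\rho\le0$ is possible only if $\rho>\rho_0$. Indeed, suppose that $R=-Q_\rho\ge0$ for all $y$. Then \eqref{sub} shows that $R\ge cI$ and that $T_0R\le\rho'R$ for some $\rho'<\rho$. Iterating, we get $a_{ni}\le C(\rho')^i$, so that $\rho_0\le\rho'<\rho$.

Let $\rho\in(\rho_1,\rho_0)$ belong to the resolvent set. By the claim, there are $y$ and $f$ with $\la Q_\rho(y)f,f\ra>0$. By \eqref{semi}, \eqref{conv} and \eqref{sub}, we have $T_\kappa Q_\rho\ge\rho Q_\rho$ for all small $\kappa$. Since $T_\kappa$ preserves order and $Q_\rho\le CI$,
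\[
C\,a_{ni}(\kappa,s)\|f\|_\cH^2\ge\la T_\kappa^iQ_\rho(y)f,f\ra\ge\rho^i\la Q_\rho(y)f,f\ra
\]
for all $i$. Thus $e^{n\gamma(\kappa)}\ge\rho$. As $\rho$ can be taken arbitrarily close to $\rho_0$, we conclude that $\gamma(\kappa)\to\gamma(0,s)$.

Finally, the Neumann series shows that $Q_\rho\le0$ for $\rho>\rho_0$. If $\rho_0$ were in the resolvent set, continuity would give $Q_{\rho_0}\le0$, contrary to the claim. Hence $\rho_0$ is an isolated eigenvalue.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T:B} and \ref{T:S}]
By Proposition \ref{P:stab}, we have $\limsup_{\kappa\to0}\gamma(\kappa)\le\inf_s\gamma(0,s)$. Given $\delta>0$, Proposition \ref{P:loc} provides an $s$ with $\Lambda(s)\le\gl+\delta$. If $\gamma(0,s)\le\Lambda(s)$, then Proposition \ref{P:low} gives
\[
\gamma(0,s)\le\liminf_{\kappa\to0}\gamma(\kappa)+\delta .
\]
Otherwise, the same inequality follows from Proposition \ref{P:stab}. Hence $\gamma_*$ exists and equals $\inf_s\gamma(0,s)$. The lower bounds are contained in Propositions \ref{P:loc} and \ref{P:low}.

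If $\gamma_*>\gl$, then $\{s:\Lambda(s)<\gamma_*\}$ is a nonempty open interval. On this interval we have $\gamma(0,s)\ge\gamma_*>\Lambda(s)$, and Proposition \ref{P:stab} yields the second alternative.
\end{proof}

\appendix
\section{The bracket conditions}\label{s:app}

We first show that (H1) and (H2) hold whenever $\mathfrak g_y$ contains the shears
\begin{equation}\label{shear}
\sin(x_l)\,e_i,\qquad \cos(x_l)\,e_i,\qquad i\ne l .
\end{equation}
This covers the cellular flow. In the $(x_i,x_l)$-plane, the complexified shears are the Hamiltonian vector fields of $E_k=e^{\mathrm ik\cdot x}$ with $k=(\pm1,0)$ and $k=(0,\pm1)$. The Poisson bracket of $E_k$ and $E_{k'}$ is a nonzero multiple of $E_{k+k'}$, unless $k$ and $k'$ are parallel. We thus generate first all $k=(a,\pm1)$, then all $k=(a,b)$ with $a\ne0$, and finally all $k\neq0$. Consequently, $\mathfrak g_y$ contains the Hamiltonian field of every trigonometric polynomial in $(x_i,x_l)$.

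Trigonometric polynomials interpolate arbitrary jets at finitely many points. Hence these planar fields have an arbitrary value and an arbitrary trace-free derivative within their plane, and summing over the planes gives (H1). If $x_l\ne x_l'$, the planar fields also take arbitrary pairs of values in $\operatorname{span}\{e_i,e_l\}$ at $x$ and $x'$, for each $i\neq l$. This gives (H2).

For the ABC flow \eqref{abc}, the first and second $y$-derivatives show that the complexification of $\mathfrak g_y$ contains
\[
(0,1,\pm\mathrm i)\,e^{\pm\mathrm ix_1},\qquad(\pm\mathrm i,0,1)\,e^{\pm\mathrm ix_2},\qquad(1,\pm\mathrm i,0)\,e^{\pm\mathrm ix_3}.
\]
We use the identity $[aE_k,bE_{k'}]=\mathrm i\big((a\cdot k')b-(b\cdot k)a\big)E_{k+k'}$. The bracket of $(0,1,\mathrm i)e^{\mathrm ix_1}$ and $(\mathrm i,0,1)e^{\mathrm ix_2}$ is a nonzero multiple of $(\mathrm i,-\mathrm i,2)e^{\mathrm i(x_1+x_2)}$. The bracket of this field with $(-\mathrm i,0,1)e^{-\mathrm ix_2}$ is a nonzero multiple of $(0,1,3\mathrm i)e^{\mathrm ix_1}$. Together with $(0,1,\mathrm i)e^{\mathrm ix_1}$, it spans the shears \eqref{shear} with $l=1$, after taking real and imaginary parts. The other shears follow by cyclic symmetry.

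\end{document}
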